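\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{times}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ve}{\varepsilon}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\Ho}{\mathring{H}^1}
\DeclareMathOperator{\Div}{div}

\title[MEMS with Inertia and the Hyperbolic Obstacle Problem]
{A Constrained Model for MEMS with Inertia: the Obstacle Problem for the Wave Equation in Dimensions Two and Three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
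A wave equation with a unilateral constraint is studied. It describes a membrane with inertia hitting a rigid obstacle, such as the ground plate of a microelectromechanical system (MEMS). Global weak solutions, whose contact force acts only on the contact set, are shown to exist in space dimensions two and three for all data of finite energy, without bending or viscosity. The key fact is that the indefinite Lagrangian $|\nabla u|^2-|\partial_tu|^2$ is weakly lower semicontinuous along supersolutions of the wave equation. This property is proved to hold if and only if the space dimension is at most three. Weak-strong uniqueness before touchdown, convergence to the parabolic MEMS model for vanishing inertia, and the large time behavior are also established.
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the hyperbolic inclusion
\begin{subequations}\label{M}
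\begin{align}
\gamma^2\partial_t^2u+\partial_t u-\Delta u+\partial\mathbb{I}_{[-1,\infty)}(u)&\owns-\frac{\lambda}{2(1+u+W(x))^2}\,,&& t>0\,,\ x\in D\,,\label{Ma}\\
u&=0\,,&& t>0\,,\ x\in\partial D\,,\\
(u,\partial_tu)(0)&=(u_0,u_1)\,,&& x\in D\,,
\end{align}
\end{subequations}
and with the obstacle problem for the wave equation, of which it is a particular case. In \eqref{M}, $u$ is the deflection of the elastic membrane of a microelectromechanical system (MEMS). A voltage, whose strength is measured by $\lambda>0$, pulls the membrane towards a rigid plate at height $-1$. The function $W\ge0$ describes a dielectric coating, and $\gamma>0$ weighs inertia against damping. The subdifferential of the indicator function $\mathbb{I}_{[-1,\infty)}$ is the reaction of the plate. The physical dimension of $D\subset\R^d$ is $d=2$.

The classical MEMS equation has $W=0$ and no constraint, and it loses its meaning when the membrane touches the plate, see \cite{LWs} and, for $\gamma>0$, \cite{KLNT}. Lauren\c{c}ot and Walker derived the constrained model in \cite{LWd}. They proved in \cite{LW} that for $\gamma=0$ it has global solutions, and that above a threshold $\Lambda_z$ for $\lambda$ every stationary solution is \emph{zipped}, that is, equal to $-1$ on a set of positive measure. Inertia is left out in \cite{LW}. Yet it matters most when the membrane snaps down, and simulations and experiments indicate that it lowers the voltage at which this happens \cite[Section~1.3]{LWs}.

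Restoring inertia leads to an old problem in the theory of variational inequalities. If $\zeta$ denotes the selection of $\partial\mathbb{I}_{[-1,\infty)}(u)$ in \eqref{Ma}, then one has to achieve
\begin{equation}\label{compl}
u\ge-1\,,\qquad \zeta\le0\,,\qquad (1+u)\,\zeta=0\,.
\end{equation}
Because of impacts, $\zeta$ is only a measure. The first two conditions survive any weak limit. The third one says that the plate pushes only where it is touched, and it is the real issue. Without it, the function $u\equiv0$ would be an energy preserving solution to \eqref{M} starting from rest, however large the voltage.

For strings, that is, for $d=1$, the energy controls a H\"older norm of $u$, and there is a rich theory due to Amerio and Prouse \cite{AP}, Schatzman \cite{Sc}, Bamberger and Schatzman \cite{BaS}, and Maruo \cite{Ma}, see also \cite{Ki,FF}. For $d\ge2$, functions of finite energy need not be continuous. Approximate solutions might touch the obstacle along many thin spikes which disappear in the limit and leave a force behind, as in the homogenization of perforated domains \cite{CM}. Existence is known if the constraint acts only on the boundary \cite{LS,Kim}, or if the equation contains a viscous term such as $-\Delta\partial_tu$ \cite{JMNS,BRSS}. Bonafini, Novaga, and Orlandi \cite{BNO} constructed limits of a time-discrete scheme in every dimension, see also \cite{BLNO}, but their notion of solution does not include the last condition in \eqref{compl}. To our knowledge, the existence of solutions satisfying all of \eqref{compl} has remained open for every $d\ge2$.

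We prove it here for $d\le3$, for general obstacles and variable coefficients, with or without damping. The proof rests on a one-sided compensated compactness theorem, which we show to be false for $d\ge4$. As in \cite{Kim,JMNS,BRSS}, no impact law is prescribed, and we claim neither uniqueness after the first contact nor conservation of energy. Precise statements follow.

\section{Main Results}\label{S2}

Throughout, $D\subset\R^d$ is a bounded smooth domain, $Q:=(0,\infty)\times D$, and $Q_T:=(0,T)\times D$. We write $(\cdot,\cdot)$ for the scalar product of $L_2(D)$ and $\Ho(D)$ for the functions in $H^1(D)$ with zero trace. Points of space-time are denoted by $X=(t,x)$, and $\nabla_X:=(\partial_t,\nabla)$, $\Box:=\partial_t^2-\Delta$.

\subsection{Obstacle Problem}

We consider the more general problem
\begin{equation}\label{P}
\rho\,\partial_t^2u+\kappa\,\partial_tu-\Div(a\nabla u)+\partial\mathbb{I}_{\cA}(u)\owns f(t,x,u)\,,\qquad (u,\partial_tu)(0)=(u_0,u_1)\,,
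\end{equation}
under the following standing assumptions. The number $\kappa$ is non-negative, the function $\rho\in C(\bar D)$ is positive, and the matrix field $a\in C(\bar D;\R^{d\times d})$ is symmetric and positive definite. The Carath\'eodory function $f$ satisfies
\begin{equation}\label{f}
|f(t,x,r)|\le k(t,x)\,,\quad r\in\R\,,\qquad\text{with } k\in L_2(Q_T)\text{ for all }T>0\,,
\end{equation}
and we write $f(u)$ for $f(\cdot,\cdot,u)$. The set $\cA\subset\Ho(D)$ is non-empty, closed, and convex, and
\begin{equation}\label{A}
z+\phi\in\cA\quad\text{and}\quad z+\phi\,(\tilde z-z)\in\cA\qquad\text{for } z,\tilde z\in\cA\,,\ \phi\in C_c^\infty(D;[0,1])\,.
\end{equation}
The main example is $\cA=\{z\in\Ho(D)\,;\,z\ge\psi\text{ a.e.}\}$ with a measurable obstacle $\psi$. Thin obstacles also satisfy \eqref{A}.

Let $\cH$ be the space of functions belonging to $L_2(0,T;\Ho(D))\cap W_2^1(0,T;L_2(D))$ for all $T>0$, let $\cH_c$ consist of those which vanish for large $t$, and put $\cK:=\{v\in\cH\,;\,v(t)\in\cA\text{ for a.e. }t\}$. We set
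$$
\fa(z,\tilde z):=\int_Da\nabla z\cdot\nabla\tilde z\,\rd x\,,\qquad E(z,p):=\frac12(\rho p,p)+\frac12\fa(z,z)\,.
$$
The reaction of the obstacle on $u\in\cH$, tested with $w\in\cH_c$, is
$$
\cR(u;w):=-(\rho u_1,w(0))+\int_0^\infty\big[-(\rho\partial_tu,\partial_tw)+\fa(u,w)+(\kappa\partial_tu-f(u),w)\big]\,\rd t\,.
$$

\begin{definition}\label{Def}
Let $u_0\in\cA$ and $u_1\in L_2(D)$. A function $u\in\cK$ with $u(0)=u_0$ is an \emph{energy solution} to \eqref{P} if
\begin{equation}\label{VI}
\cR(u;v-u)\ge0\qquad\text{for all } v\in\cK\text{ with } v-u\in\cH_c\,,
\end{equation}
and if, for a.e. $t>0$,
\begin{equation}\label{EI}
E(u(t),\partial_tu(t))+\kappa\int_0^t\|\partial_tu\|_2^2\,\rd s\le E(u_0,u_1)+\int_0^t(f(u),\partial_tu)\,\rd s\,.
\end{equation}
\end{definition}

By \eqref{EI}, an energy solution belongs to $L_\infty(0,T;\Ho(D))\cap W^1_\infty(0,T;L_2(D))$ for all $T>0$. It is thus weakly continuous in $\Ho(D)$. Our main result reads as follows.

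\begin{thm}[{\bf Existence}]\label{TE}
Let $d\le3$. For all $u_0\in\cA$ and $u_1\in L_2(D)$, problem \eqref{P} has an energy solution.
\end{thm}

The quadratic part of $-\cR(u;v-u)$ contains the Lagrangian $a\nabla u\cdot\nabla u-\rho|\partial_tu|^2$. To pass to a weak limit in \eqref{VI}, one needs its integral to be lower semicontinuous, although it is concave in $\partial_tu$. For free waves it is weakly continuous by the div-curl lemma \cite{Mu78}, and this is what is used for boundary obstacles in \cite{Kim}. Here the div-curl lemma does not apply: a bounded sequence of non-negative elements of $H^{-1}$ is locally compact in $W_q^{-1}$ for $q<2$ \cite{Mu81}, but not for $q=2$. The next theorem shows that the sign of the reaction nevertheless gives the required inequality.

\begin{thm}[{\bf Lower Semicontinuity of the Lagrangian}]\label{TL}
Let $\Omega\subset\R^{1+d}$ be open and bounded, and let $A$ be a continuous field of symmetric matrices on $\Omega$ with one negative and $d$ positive eigenvalues. Suppose that $u_n\rightharpoonup u$ in $H^1(\Omega)$ and
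$$
-\Div_X(A\nabla_Xu_n)=\mu_n+r_n\quad\text{in }\ \mathcal{D}'(\Omega)\,,
$$
where $\mu_n\ge0$ and $(r_n)$ is relatively compact in $H^{-1}(\Omega)$.
\begin{itemize}
\item[(i)] If $d\le3$, then, for all non-negative $\varphi\in C_c(\Omega)$,
\begin{equation}\label{lsc}
\int_\Omega\varphi\,A\nabla_Xu\cdot\nabla_Xu\,\rd X\le\liminf_{n\to\infty}\int_\Omega\varphi\,A\nabla_Xu_n\cdot\nabla_Xu_n\,\rd X\,.
\end{equation}
\item[(ii)] For every $d\ge4$, inequality \eqref{lsc} can fail, even if $r_n=0$ and $A=A_0:=\mathrm{diag}(-1,1,\dots,1)$.
\end{itemize}
\end{thm}

Part~(i) is proved in Section~\ref{S3}. For $d\le3$ the forward fundamental solution of the wave equation is a non-negative measure. Averaging it over wave speeds close to one preserves its sign and removes the singularity of its symbol on the light cone. The result is a bounded quadratic form on $H^{-1}$ which is non-negative on non-negative measures and which, evaluated at $\Box u$, almost reproduces the Lagrangian. Part~(ii) is proved in Section~\ref{S4} by means of focusing waves. It shows the limit of the method, and existence for $d\ge4$ remains open.

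Energy solutions continue the unconstrained motion: they cannot leave it before it reaches the obstacle.

\begin{thm}[{\bf Weak-Strong Uniqueness}]\label{TU}
Assume that $f(t,x,\cdot)$ is Lipschitz continuous, uniformly in $(t,x)$. Let $U\in W_2^2(0,T;L_2(D))\cap W_2^1(0,T;\Ho(D))$ solve
$$
\rho\,\partial_t^2U+\kappa\,\partial_tU-\Div(a\nabla U)=f(U)\ \text{ in } Q_T\,,\qquad (U,\partial_tU)(0)=(u_0,u_1)\,,
$$
and suppose that there is $\delta>0$ with $U(t)+\delta\partial_tU(t)\in\cA$ for a.e. $t\in(0,T)$. Then every energy solution to \eqref{P} coincides with $U$ in $Q_T$.
\end{thm}

For an obstacle $\psi$, the last assumption holds if $\partial_tU$ is bounded and $U-\psi$ is bounded below by a positive constant. Theorems~\ref{TE} and~\ref{TU} are proved in Section~\ref{S5}.

\subsection{MEMS Model}

Assume that $W$ is a non-negative measurable function with
\begin{equation}\label{W}
1/W\in L_4(D)\,,
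\end{equation}
and put $g_W(z):=\frac12(1+z+W)^{-2}$. Then \eqref{M} is of the form \eqref{P} with $\rho=\gamma^2$, $\kappa=1$, $a=\mathrm{Id}$,
$$
\cA=\{z\in\Ho(D)\,;\,z\ge-1\}\,,\qquad f(t,x,r)=-\lambda\, g_W(\max\{r,-1\})(x)\,,
$$
and \eqref{EI} becomes
\begin{equation}\label{EM}
\frac{\gamma^2}{2}\|\partial_tu(t)\|_2^2+\mathcal{E}_W(u(t))+\int_0^t\|\partial_tu\|_2^2\,\rd s\le\frac{\gamma^2}{2}\|u_1\|_2^2+\mathcal{E}_W(u_0)\,,
\end{equation}
where
$$
\mathcal{E}_W(z):=\frac12\|\nabla z\|_2^2-\frac\lambda2\int_D\frac{\rd x}{1+z+W}\ge\frac12\|\nabla z\|_2^2-\frac{\lambda}{2}\Big\|\frac1W\Big\|_1\,.
$$

\begin{cor}[{\bf Continuation Beyond Touchdown}]\label{CM}
Let $d\le3$, $\gamma>0$, $\lambda>0$, and assume \eqref{W}. For all $u_0\in\cA$ and $u_1\in L_2(D)$, problem \eqref{M} has an energy solution. For each energy solution $u$, the distribution
$$
\zeta:=-\gamma^2\partial_t^2u-\partial_tu+\Delta u-\lambda g_W(u)
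$$
is a non-positive Radon measure on $Q$. It is concentrated on the set where the quasi-continuous representative of $u\in H^1_{loc}(Q)$ equals $-1$. Moreover, $\partial_tu(t)$ has an essential weak limit in $L_2(D)$ as $t\to0$, and this limit equals $u_1$ a.e. in $\{u_0>-1\}$.
\end{cor}

Thus all of \eqref{compl} holds. Our next result derives the parabolic model of \cite{LW} from the model with inertia. The error bound is the same for all energy solutions, however the membrane rebounds.

\begin{thm}[{\bf Vanishing Inertia}]\label{TG}
Let $1/W\in L_\infty(D)$, $\lambda>0$, $u_0\in\cA$, and $u_1\in L_2(D)$, and let $U$ be the solution to \eqref{M} with $\gamma=0$ and $U(0)=u_0$. For each $T>0$ there is $C>0$ such that, for all $\gamma\in(0,1]$, every energy solution $u$ to \eqref{M} satisfies
$$
\sup_{t\in[0,T]}\|u(t)-U(t)\|_2^2+\int_0^T\|\nabla(u-U)\|_2^2\,\rd t\le C\gamma^2\,.
$$
\end{thm}

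We finally describe the set $\omega(u)$ of cluster points of $u(t)$ in $L_2(D)$ as $t\to\infty$.

\begin{thm}[{\bf Large Time Behavior}]\label{TT}
Assume \eqref{W} and let $u$ be an energy solution to \eqref{M}. Then $\omega(u)\ne\emptyset$, and each element of $\omega(u)$ is a stationary solution in $\cA\cap H^2(D)$. If $\lambda>\Lambda_z$, then all of them are zipped, and the measure $\zeta$ charges $(T,\infty)\times D$ for every $T>0$.
\end{thm}

These two theorems are proved in Section~\ref{S6}.

\section{Lower Semicontinuity when $d\le3$}\label{S3}

In this section $d\le3$. We write $\Xi=(\tau,\xi)$ for the variable dual to $X$, $\hat\nu$ for the unitary Fourier transform of $\nu$, and
$$
q(\Xi):=|\xi|^2-\tau^2
$$
for the symbol of $\Box$. The space $H^{-1}=H^{-1}(\R^{1+d})$ consists of real distributions and carries the norm $\|(1+|\Xi|^2)^{-1/2}\hat\nu\|_2$.

Fix an even non-negative function $\omega\in C_c^\infty((-1,1))$ with integral one. For $\eta\in(0,1/2]$ and $\sigma\ge1$ we define
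\begin{equation}\label{m}
m_{\eta,\sigma}(\Xi):=\int_{-1}^1\frac{\omega(s)\,\rd s}{(1+\eta s)|\xi|^2+(\sigma+i\tau)^2}\,,\qquad P_{\eta,\sigma}(\nu):=\int_{\R^{1+d}}m_{\eta,\sigma}\,|\hat\nu|^2\,\rd\Xi\,.
\end{equation}
The denominator does not vanish, since $(\sigma+i\tau)^2\notin(-\infty,0]$.

\begin{lem}\label{L1}
There is $C_0>0$, independent of $\eta$ and $\sigma$, such that
\begin{align}
|m_{\eta,\sigma}(\Xi)|&\le\frac{C_0}{\eta\,(\sigma^2+|\Xi|^2)}\,,\label{m1}\\
|q(\Xi)^2m_{\eta,\sigma}(\Xi)-q(\Xi)|&\le C_0\,\eta\,|\Xi|^2+C(\eta,\sigma)(1+|\Xi|)\,.\label{m2}
\end{align}
\end{lem}

\begin{proof}
For $\tilde\omega\in C_c^\infty((-1,1))$ we have
\begin{equation}\label{cauchy}
\left|\int_{-1}^1\frac{\tilde\omega(s)}{s-z}\,\rd s\right|\le\frac{C(\tilde\omega)}{1+|z|}\,,\qquad z\in\mathbb{C}\setminus[-1,1]\,.
\end{equation}
This is obvious for $|z|\ge2$. For non-real $z$ with $|z|\le2$, the integral equals $-\int\tilde\omega'(s)\log(s-z)\,\rd s$, which is bounded uniformly in $z$. The remaining values of $z$ are reached by continuity.

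We may assume $\xi\neq0$. Put $q_\sigma:=|\xi|^2+(\sigma+i\tau)^2$ and $z:=-q_\sigma/(\eta|\xi|^2)$. The denominator in \eqref{m} is $\eta|\xi|^2(s-z)$, so that $z\notin[-1,1]$, and \eqref{cauchy} gives $|m_{\eta,\sigma}|\le C/(\eta|\xi|^2+|q_\sigma|)$. Since $\sigma^2+|\Xi|^2\le|q_\sigma|+2|\xi|^2$, this proves \eqref{m1}.

Next, the identity $z^2/(s-z)=s^2/(s-z)-s-z$ and the evenness of $\omega$ yield
$$
q_\sigma^2\,m_{\eta,\sigma}=\eta|\xi|^2\int_{-1}^1\frac{z^2\omega(s)}{s-z}\,\rd s=q_\sigma+\eta|\xi|^2\int_{-1}^1\frac{s^2\omega(s)}{s-z}\,\rd s\,.
$$
Hence $|q_\sigma^2m_{\eta,\sigma}-q_\sigma|\le C_0\eta|\xi|^2$ by \eqref{cauchy}. As $|q_\sigma-q|\le\sigma^2+2\sigma|\tau|$, estimate \eqref{m2} follows from this and \eqref{m1}.
\end{proof}

Since $m_{\eta,\sigma}(-\Xi)=\overline{m_{\eta,\sigma}(\Xi)}$, it follows from \eqref{m1} that $P_{\eta,\sigma}$ is a real quadratic form on $H^{-1}$ with
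\begin{equation}\label{Pcont}
|P_{\eta,\sigma}(\nu)-P_{\eta,\sigma}(\tilde\nu)|\le\frac{C_0}{\eta}\,\|\nu-\tilde\nu\|_{H^{-1}}\big(\|\nu\|_{H^{-1}}+\|\tilde\nu\|_{H^{-1}}\big)\,.
\end{equation}
By dominated convergence, \eqref{m1} also gives
\begin{equation}\label{Pzero}
\lim_{\sigma\to\infty}P_{\eta,\sigma}(\nu)=0\,,\qquad\nu\in H^{-1}\,.
\end{equation}

The dimension enters only through the following lemma. Its mechanism is the one behind the lower semicontinuity of energies with positive kernels in potential theory.

\begin{lem}\label{L2}
If $\nu_n\ge0$ and $\nu_n\rightharpoonup\nu$ in $H^{-1}$, then
$$
\liminf_{n\to\infty}P_{\eta,\sigma}(\nu_n-\nu)\ge-P_{\eta,\sigma}(\nu)\,.
$$
\end{lem}

\begin{proof}
Let $F_c$ be the forward fundamental solution of $\partial_t^2-c^2\Delta$. By the formulas of d'Alembert, Poisson, and Kirchhoff, $F_c(t,\cdot)$ is a non-negative measure of mass $t$ for each $t>0$, and
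$$
\int_{\R^{1+d}} e^{-iX\cdot\Xi}\,e^{-\sigma t}\,\rd F_c(X)=\int_0^\infty e^{-(\sigma+i\tau)t}\,\frac{\sin(ct|\xi|)}{c|\xi|}\,\rd t=\frac1{c^2|\xi|^2+(\sigma+i\tau)^2}\,.
$$
Thus $m_{\eta,\sigma}$ is the symbol of the convolution with the finite non-negative measure
$$
K:=e^{-\sigma t}\int_{-1}^1\omega(s)\,F_{\sqrt{1+\eta s}}\,\rd s\,.
$$
Consequently, $P_{\eta,\sigma}(\phi)=\int(K*\phi)\,\phi\,\rd X\ge0$ for non-negative $\phi\in L_2(\R^{1+d})$. Mollification and \eqref{Pcont} extend this to $P_{\eta,\sigma}(\nu_n)\ge0$. It remains to note that, by weak convergence,
$$
P_{\eta,\sigma}(\nu_n)=P_{\eta,\sigma}(\nu_n-\nu)+P_{\eta,\sigma}(\nu)+o(1)\,.
$$
\end{proof}

We now localize and freeze the coefficients, as is customary in compensated compactness with variable coefficients \cite{Ge,Ta}.

\begin{proof}[Proof of Theorem~\ref{TL}~(i)]
Passing to a subsequence, we may assume that the lower limit in \eqref{lsc} is a limit and that $r_n\to r$ in $H^{-1}(\Omega)$. Put $\mu:=-\Div_X(A\nabla_Xu)-r$ and $w_n:=u_n-u$. Then $w_n\to0$ in $L_{2,loc}(\Omega)$. Since the mixed terms tend to zero, we have to prove that
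\begin{equation}\label{goal}
\liminf_{n\to\infty}\int_\Omega\varphi\,A\nabla_Xw_n\cdot\nabla_Xw_n\,\rd X\ge0\,.
\end{equation}
We claim that, given $\ve>0$, each $X_0\in\Omega$ has a neighborhood $B\subset\Omega$ such that
\begin{equation}\label{claim}
\liminf_{n\to\infty}\int_\Omega\chi^2\big(A\nabla_Xw_n\cdot\nabla_Xw_n+\ve|\nabla_Xw_n|^2\big)\,\rd X\ge0\,,\qquad\chi\in C_c^\infty(B)\,.
\end{equation}
This implies \eqref{goal}. Indeed, by uniform approximation we may take $\varphi=\phi^2$ with $\phi\in C_c^\infty(\Omega)$. Cover the support of $\phi$ by finitely many such neighborhoods $B_j$, and choose $\chi_j\in C_c^\infty(B_j)$ with $\sum_j\chi_j^2=1$ on this support. Summing \eqref{claim} for $\chi=\phi\chi_j$ and letting $\ve\to0$ gives \eqref{goal}.

As $\ve$ is arbitrary in the claim, a linear change of variables allows us to assume that $A(X_0)=A_0$. Fix $\eta$ with $C_0\eta\le\ve/2$. Then choose $B$ so small that $\delta:=\sup_B|A-A_0|$ satisfies
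$$
\delta\le1\qquad\text{and}\qquad(1+3C_0/\eta)\,\delta\le\ve/2\,.
$$
For $\chi\in C_c^\infty(B)$, and after approximating $|\chi|$ uniformly by smooth functions, we may assume $\chi\ge0$. Set
$$
v_n:=\chi w_n\,,\qquad\nu_n:=\chi\mu_n\ge0\,,\qquad\nu:=\chi\mu\,,
$$
all extended by zero, so that $\nu_n\rightharpoonup\nu$ in $H^{-1}$. Since $\Box=-\Div_X(A_0\nabla_X)$,
\begin{align*}
\Box v_n={}&\nu_n-\nu+\Div_X\big((A-A_0)\nabla_Xv_n\big)\\
&+\chi(r_n-r)-A\nabla_Xw_n\cdot\nabla_X\chi-\Div_X(w_nA\nabla_X\chi)\,.
\end{align*}
The second line tends to zero in $H^{-1}$ by Rellich's theorem. Therefore
$$
\|\Box v_n\|_{H^{-1}}\le\|\nabla_Xv_n\|_2\,,\qquad\|\Box v_n-(\nu_n-\nu)\|_{H^{-1}}\le\delta\|\nabla_Xv_n\|_2+o(1)\,.
$$
Let $\sigma\ge1$ be fixed. Because $(v_n)$ is bounded in $H^1$ and tends to zero in $L_2$, we have $\int(1+|\Xi|)|\hat v_n|^2\,\rd\Xi\to0$. Using first \eqref{m2} and then \eqref{Pcont}, we find
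\begin{align*}
\int A\nabla_Xv_n\cdot\nabla_Xv_n\,\rd X&\ge\int q\,|\hat v_n|^2\,\rd\Xi-\delta\|\nabla_Xv_n\|_2^2\\
&\ge P_{\eta,\sigma}(\Box v_n)-(\delta+C_0\eta)\|\nabla_Xv_n\|_2^2-o(1)\\
&\ge P_{\eta,\sigma}(\nu_n-\nu)-\ve\|\nabla_Xv_n\|_2^2-o(1)\,.
\end{align*}
Now $\nabla_Xv_n-\chi\nabla_Xw_n\to0$ in $L_2$. By Lemma~\ref{L2}, the left-hand side of \eqref{claim} is thus at least $-P_{\eta,\sigma}(\nu)$. Neither $\eta$ nor $B$ depends on $\sigma$, so we may let $\sigma\to\infty$, and \eqref{claim} follows from \eqref{Pzero}.
\end{proof}

\section{A Counterexample when $d\ge4$}\label{S4}

It suffices to treat $d=4$, since the example can be taken independent of any further variables. We write $r=|x|$. The idea is to create a wave by a positive impulse on one space-like hypersurface and to stop it by a positive impulse on another. The wave vanishes on both, so these impulses do not contribute to $u\,\Box u$. In between, focusing makes the wave negative somewhere, and a third positive impulse is applied there.

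\begin{lem}\label{L3}
There are $\Lambda>1$ and a locally Lipschitz function $U$ on $\R^{1+4}\setminus\{0\}$ such that $U(\Lambda X)=\Lambda^{-3/2}U(X)$, the distribution $\Box U$ is a non-negative measure, and the measure $U\,\Box U$ is non-positive and not zero.
\end{lem}

\begin{proof}
Let $Y$ be the even solution to
$$
\big((1-s^2)Y'\big)'+\tfrac34Y=0\ \text{ in }(-1,1)\,,\qquad Y(0)=1\,.
$$
A direct computation shows that $Z:=r^{-3/2}Y(t/r)$ solves $\Box Z=0$ in $\{|t|<r\}$. If $Y$ were positive on $[0,1)$, then $(1-s^2)Y'$ would be negative and decreasing on $(0,1)$, and $Y(s)$ would tend to $-\infty$ as $s\to1$. Hence $Y$ has a first zero $s_1\in(0,1)$, and $Y'(s_1)<0$. On $\{|t|=s_1r\}$ we have $|\nabla Z|=s_1|\partial_tZ|\ne0$. We can thus choose $0<s_0<s_1<s_2<1$ such that
\begin{equation}\label{Z}
\begin{gathered}
Z>0\ \text{ on }\{|t|=s_0r\}\,,\qquad Z<0\ \text{ on }\{|t|=s_2r\}\,,\\
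|\partial_tZ|>|\nabla Z|\ \text{ in }\ \Sigma:=\{s_0r\le|t|\le s_2r\}\,,
\end{gathered}
\end{equation}
the origin being always excluded. Put $\Gamma:=\{|t|\le s_2r\}$, fix a unit vector $e\in\R^4$, and let
$$
G:=\{X\in\Gamma\,;\,|x-e|\le|t|+1/2\}\,.
$$
This set is compact, with $r\ge1/4$ on $G$ and $|t|\ge s_0/4$ on $G\cap\Sigma$.

Let $z$ solve $\Box z=0$ with smooth compactly supported Cauchy data and $z(0,0)=-2$. The standard decay estimate in four space dimensions \cite[Chapter~I]{So} reads $|z|+|\nabla_Xz|\le C|t|^{-3/2}$. Hence $z_j(t,x):=z(jt,j(x-e))$ satisfies
$$
|z_j|+|\nabla_Xz_j|\le Cj^{-1/2}\ \text{ on } G\cap\Sigma\,,\qquad (Z+z_j)(0,e)=-1\,.
$$
Fix $j$ so large that $z_j$ vanishes on $\Gamma\setminus G$ and that $Z+z_j$ still satisfies \eqref{Z}. Next, let $b\ge0$ be a non-zero smooth function supported in a small ball around $(0,e)$, which is contained in $G\setminus\Sigma$ and on which $Z+z_j<-1/2$. Let $y$ solve $\Box y=b$ and vanish for $t\le-1$. If the ball is small, then $y$ vanishes on $\Gamma\setminus G$. Put $w:=z_j+y$. After multiplying $b$ by a small positive constant, $Z+w$ satisfies \eqref{Z} and is negative on the support of $b$.

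Choose $\Lambda>1$ such that the sets $\Lambda^lG$, $l\in\mathbb{Z}$, are pairwise disjoint, and define
$$
\tilde Z(X):=Z(X)+\sum_{l\in\mathbb{Z}}\Lambda^{3l/2}w(\Lambda^lX)\,,\qquad X\in\Gamma\,.
$$
Since $Z$ is homogeneous of degree $-3/2$, the function $\tilde Z$ satisfies \eqref{Z}, and $\Box\tilde Z=0$ in $\Sigma$. We finally set $U:=\tilde Z$ in $\Gamma\setminus\Sigma$, $U:=\max\{\tilde Z,0\}$ in $\Sigma$, and $U:=0$ outside $\Gamma$. Then $U$ is locally Lipschitz, has the stated scaling property, and
$$
\Box U=\sum_{l\in\mathbb{Z}}\Lambda^{7l/2}b(\Lambda^l\,\cdot)+\frac{|\partial_t\tilde Z|^2-|\nabla\tilde Z|^2}{|\nabla_X\tilde Z|}\,\rd S\,,
$$
where $\rd S$ is the surface measure on $\Sigma\cap\{\tilde Z=0\}$. Both terms are non-negative. Moreover, $U$ is negative on the support of the first one and vanishes on that of the second.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{TL}~(ii)]
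Put $R:=t^2/4+r^2$ and $V:=R^{-3/4}$. Away from the origin,
$$
\Box V=\frac32\,R^{-11/4}\Big(\frac{15}{4}R+\frac{7}{32}t^2-\frac72r^2\Big)\ge\frac38\,|X|^{-7/2}\,.
$$
For small $\delta>0$ we define
$$
v:=\Theta\,(U+\delta V)\,,\qquad\Theta(X):=\frac{1}{\cosh(\delta^2\log|X|)}\,.
$$
We have $|U|+|X||\nabla_XU|\le C|X|^{-3/2}$ by scaling, the same bound for $V$, and $|X||\nabla_X\Theta|+|X|^2|\nabla_X^2\Theta|\le C\delta^2\Theta$. Hence
\begin{equation}\label{boxv}
\Box v=\Theta\,\big(\Box U+\delta\,\Box V+O(\delta^2)|X|^{-7/2}\big)\ge0\quad\text{in }\ \R^{1+4}\setminus\{0\}
\end{equation}
if $\delta$ is small. Since $\Theta^2|X|^{-5}$ is integrable, $\nabla_Xv$ and $v/|X|$ belong to $L_2(\R^{1+4})$. We may therefore cut off near the origin and near infinity, and obtain that $\Box v\ge0$ in all of $\R^{1+4}$ and that
$$
I:=\int_{\R^{1+4}}\big(|\nabla v|^2-|\partial_tv|^2\big)\,\rd X=\sum_{l\in\mathbb{Z}}\int_{\{\Lambda^l\le|X|<\Lambda^{l+1}\}}v\,\rd(\Box v)\,.
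$$
The measures $U\,\Box U$, $V\,\Box U$, and $|X|^{-5}\rd X$ are invariant under dilation by $\Lambda$, and $\Theta=\Theta_l(1+O(\delta^2))$ on the $l$-th annulus for some number $\Theta_l>0$. By Lemma~\ref{L3} and \eqref{boxv}, the $l$-th term of the sum equals $\Theta_l^2(-c+O(\delta))$ with $c>0$, uniformly in $l$. Thus $I<0$ for small $\delta$.

Finally, the functions $u_n(X):=n^{3/2}v(nX)$ satisfy $\Box u_n\ge0$ and tend weakly to zero in $H^1$ of the unit ball, whereas
$$
\lim_{n\to\infty}\int\varphi\,\big(|\nabla u_n|^2-|\partial_tu_n|^2\big)\,\rd X=\varphi(0)\,I\,.
$$
This violates \eqref{lsc} whenever $\varphi(0)>0$.
\end{proof}

\section{The Evolution Problem: Existence and Weak-Strong Uniqueness}\label{S5}

We first deduce from Theorem~\ref{TL} that the variational inequality \eqref{VI} is stable under weak convergence.

\begin{prop}[{\bf Weak Stability}]\label{PS}
Let $d\le3$, $u_n\in\cH$, and $u\in\cK$. Assume that, for all $T>0$, $u_n\rightharpoonup u$ in $H^1(Q_T)$ and $(\nabla_Xu_n)$ is bounded in $L_\infty(0,T;L_2(D))$. Suppose that there are linear functionals $\mu_n$ on $\cH_c$ with the following properties:
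\begin{itemize}
\item[(a)] for each $T>0$ there are $\ve_n\to0$ such that $|\mu_n(w)-\cR(u_n;w)|\le\ve_n\|w\|_{H^1(Q_T)}$ for all $w\in\cH_c$ vanishing for $t\ge T$;
\item[(b)] $\mu_n(\varphi)\ge0$ for all non-negative $\varphi\in C_c^\infty(Q)$;
\item[(c)] $\liminf_{n}\mu_n(\varphi(v-u_n))\ge0$ for all $v\in\cK$ and $\varphi\in C_c^\infty([0,\infty)\times D;[0,1])$.
\end{itemize}
Then $u$ satisfies \eqref{VI}.
\end{prop}

\begin{proof}
Let $T>0$. By the Arzel\`a-Ascoli theorem, $u_n\to u$ in $C([0,T];L_2(D))$, and then $f(u_n)\to f(u)$ in $L_2(Q_T)$ by \eqref{f}. Let $A$ be the block diagonal matrix with blocks $-\rho$ and $a$. According to (a),
$$
-\Div_X(A\nabla_Xu_n)=\mu_n+f(u_n)-\kappa\partial_tu_n+o(1)\quad\text{in }\ H^{-1}(Q_T)\,.
$$
The sequence $(f(u_n)-\kappa\partial_tu_n)$ is bounded in $L_2(Q_T)$, hence relatively compact in $H^{-1}(Q_T)$. In view of (b), Theorem~\ref{TL}~(i) gives \eqref{lsc} for non-negative $\varphi\in C_c(Q_T)$. The inequality persists if $\varphi$ does not vanish at $t=0$, because the strip $\{0<t<\delta\}$ contributes at most $C\delta$ to the integrals, uniformly in $n$.

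Let $v$ and $\varphi$ be as in (c). Then
\begin{align*}
\cR(u_n;\varphi(v-u_n))={}&-\int_Q\varphi\,A\nabla_Xu_n\cdot\nabla_Xu_n\,\rd X-\big(\rho u_1,[\varphi(v-u_n)](0)\big)\\
&+\int_QA\nabla_Xu_n\cdot\big(\nabla_X(\varphi v)-u_n\nabla_X\varphi\big)\,\rd X\\
&+\int_Q\big(\kappa\partial_tu_n-f(u_n)\big)\,\varphi\,(v-u_n)\,\rd X\,.
\end{align*}
The last three terms converge to the corresponding expressions for $u$, and the first one is controlled by \eqref{lsc}. Together with (a) and (c), this gives
$$
\cR(u;\varphi(v-u))\ge\limsup_{n\to\infty}\cR(u_n;\varphi(v-u_n))\ge0\,.
$$

Assume now that $v-u$ vanishes for $t\ge T$. We take $\varphi=\theta(t)\chi_j(x)$, where $\theta=1$ on $[0,T]$, and where $\chi_j\in C_c^\infty(D;[0,1])$ equals one at distance at least $1/j$ from $\partial D$ and satisfies $|\nabla\chi_j|\le Cj$. By Hardy's inequality, $\chi_j(v-u)\to v-u$ in $H^1(Q_T)$, and \eqref{VI} follows.
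\end{proof}

Approximate solutions are provided by the implicit scheme used in \cite{Ki,BNO}. Its numerical dissipation makes the discretization errors small in a strong norm, as required by (a).

\begin{proof}[Proof of Theorem~\ref{TE}]
Let $h\in(0,1)$, $u^0:=u_0$, and $p^0:=u_1$. Given $(u^n,p^n)\in\cA\times L_2(D)$, put $f^n:=h^{-1}\int_{nh}^{(n+1)h}f(t,\cdot,u^n)\,\rd t$. Let $u^{n+1}$ be the minimizer on $\cA$ of the strictly convex and coercive functional
$$
z\longmapsto\int_D\Big[\frac{\rho}{2h^2}(z-u^n-hp^n)^2+\frac{\kappa}{2h}(z-u^n)^2-f^nz\Big]\,\rd x+\frac12\fa(z,z)\,,
$$
and set $p^{n+1}:=(u^{n+1}-u^n)/h$. The functional
$$
\ell^n(z):=\Big(\rho\,\frac{p^{n+1}-p^n}{h}+\kappa p^{n+1}-f^n,z\Big)+\fa(u^{n+1},z)\,,\qquad z\in\Ho(D)\,,
$$
then satisfies
\begin{equation}\label{EL}
\ell^n(z-u^{n+1})\ge0\,,\qquad z\in\cA\,.
\end{equation}
With $E^n:=E(u^n,p^n)$, the choice $z=u^n$ gives
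\begin{equation}\label{DE}
E^{n+1}+E(u^{n+1}-u^n,p^{n+1}-p^n)+\kappa h\|p^{n+1}\|_2^2\le E^n+h\,(f^n,p^{n+1})\,.
\end{equation}
Fix $T>0$, and let $C$ denote constants independent of $h$. Since $\sum_{nh\le T}h\|f^n\|_2\le C$ by \eqref{f}, summation of \eqref{DE} yields
\begin{equation}\label{DB}
\max_{nh\le T}E^{n+1}+\sum_{nh\le T}\Big(\|p^{n+1}-p^n\|_2^2+\|\nabla(u^{n+1}-u^n)\|_2^2\Big)\le C\,.
\end{equation}

Let $u_h$ and $p_h$ be the continuous piecewise affine functions with values $u^n$ and $p^n$ at $t=nh$. For $t\in(nh,(n+1)h)$, put $\bar u_h(t):=u^{n+1}$, $f_h(t):=f^n$, and $\ell_h(t):=\ell^n$, and note that $\partial_tu_h(t)=p^{n+1}$. By \eqref{DB}, $(\nabla_Xu_h)$ is bounded in $L_\infty(0,T;L_2(D))$ and, with norms taken in $L_2(Q_T)$,
\begin{equation}\label{err}
\begin{gathered}
\|p_h-\partial_tu_h\|+\|\nabla(\bar u_h-u_h)\|\le C\sqrt h\,,\\
\|\bar u_h-u_h\|\le Ch\,,\qquad\|\partial_tp_h\|\le C/\sqrt h\,.
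\end{gathered}
\end{equation}
Along a sequence $h\to0$ and for all $T>0$, the functions $u_h$ converge to some $u$, weakly in $H^1(Q_T)$ and strongly in $C([0,T];L_2(D))$. Then $u(0)=u_0$, and $u\in\cK$ because $\cA$ is convex and weakly closed. Moreover, $f_h\to f(u)$ in $L_2(Q_T)$. This follows from \eqref{f} and the fact that the averaging operators over the time steps are contractions converging strongly to the identity.

For $w\in\cH_c$ we define $\mu_h(w):=\int_0^\infty\ell_h(t)(w(t))\,\rd t$. Since $p_h(0)=u_1$, an integration by parts gives
$$
\mu_h(w)=-(\rho u_1,w(0))+\int_0^\infty\big[-(\rho p_h,\partial_tw)+\fa(\bar u_h,w)+(\kappa\partial_tu_h-f_h,w)\big]\,\rd t\,.
$$
Property (a) of Proposition~\ref{PS} thus follows from \eqref{err}, and (b) from \eqref{A} and \eqref{EL}. For $v$ and $\varphi$ as in (c), \eqref{A} and \eqref{EL} also imply
$$
\int_0^\infty\ell_h(t)\big([\varphi(v-\bar u_h)](t)\big)\,\rd t\ge0\,.
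$$
By the definition of $\ell^n$ and \eqref{err}, replacing $\bar u_h$ by $u_h$ changes this integral by at most
$$
C\big(1+\|\partial_tp_h\|\big)\|\bar u_h-u_h\|+C\|\nabla(\bar u_h-u_h)\|\le C\sqrt h\,.
$$
This proves (c), so that $u$ satisfies \eqref{VI}.

Finally, \eqref{DE} shows that, for $t\in(nh,(n+1)h)$,
$$
E(\bar u_h(t),\partial_tu_h(t))+\kappa\int_0^t\|\partial_tu_h\|_2^2\,\rd s\le E(u_0,u_1)+\int_0^{(n+1)h}(f_h,\partial_tu_h)\,\rd s\,.
$$
The right-hand side is locally bounded and converges pointwise to that of \eqref{EI}. We integrate over an arbitrary bounded time interval and use weak lower semicontinuity on the left. Lebesgue's differentiation theorem then gives \eqref{EI}.
\end{proof}

\begin{rem}
Proposition~\ref{PS} identifies the limits of the other usual approximations as well. For the penalty method, $\mu_n=n(\psi-u_n)_+$, and (c) holds because $\mu_n(v-u_n)\ge0$ pointwise. For the viscous problem with the additional term $-\ve\Delta\partial_tu$, the energy estimate bounds $\ve\nabla\partial_tu$ by $C\sqrt\ve$ in $L_2(Q_T)$, which gives (a).
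\end{rem}

We shall use a version of \eqref{VI} on bounded time intervals. For $w\in L_2(0,T;\Ho(D))\cap W_2^1(0,T;L_2(D))$ and a.e. $t\in(0,T)$, let
\begin{align*}
\cR_t(u;w):={}&(\rho\partial_tu(t),w(t))-(\rho u_1,w(0))\\
&+\int_0^t\big[-(\rho\partial_tu,\partial_tw)+\fa(u,w)+(\kappa\partial_tu-f(u),w)\big]\,\rd s\,.
\end{align*}
Let $v$ be a function in the same space with values in $\cA$. We test \eqref{VI} with $u+\theta(v-u)$, where the function $\theta$ of time decreases linearly from $1$ to $0$ on $[t,t+\delta]$ and is constant elsewhere. Letting $\delta\to0$, we see that every energy solution satisfies
\begin{equation}\label{VIt}
\cR_t(u;v-u)\ge0\qquad\text{for a.e. } t\in(0,T)\,.
\end{equation}

\begin{proof}[Proof of Corollary~\ref{CM}]
By \eqref{W}, condition \eqref{f} holds with $k=\lambda/(2W^2)$, so that Theorem~\ref{TE} applies. Let $u$ be an energy solution and $\varphi\in C_c^\infty(Q;[0,1])$. Taking $v=u+\varphi$ in \eqref{VI} shows that $-\zeta\in H^{-1}_{loc}(Q)$ is non-negative, hence a Radon measure. Taking $v=u-\varphi(1+u)$ gives $\langle-\zeta,\varphi(1+u)\rangle\le0$. A non-negative element of $H^{-1}$ acts on $\Ho$ by integration of the quasi-continuous representative \cite[Chapter~3]{HP}. Since that of $1+u$ is non-negative quasi-everywhere, it vanishes $\zeta$-a.e.

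Next, let $\phi\in C_c^\infty(D;[0,1])$. As $\zeta\le0$, the function $t\mapsto(\partial_tu(t),\phi)$ agrees a.e. with the sum of a non-decreasing and an absolutely continuous function. Since $\partial_tu$ is bounded in $L_2(D)$, it has an essential weak limit $p$ as $t\to0$. Letting $t\to0$ in \eqref{VIt} with $v\equiv z\in\cA$, we find $(p-u_1,z-u_0)\ge0$. The choices $z=u_0+\phi$ and $z=u_0-\phi(1+u_0)$ show that $p\ge u_1$ and $(p-u_1)(1+u_0)=0$.
\end{proof}

We next compare an energy solution with an unconstrained motion by a relative energy argument. The work done by the reaction is controlled by \eqref{VIt}.

\begin{proof}[Proof of Theorem~\ref{TU}]
Let $u$ be an energy solution, and put
$$
w:=u-U\,,\qquad e:=E(w,\partial_tw)\,,\qquad G_u:=f(u)-\kappa\partial_tu\,,\qquad G_U:=f(U)-\kappa\partial_tU\,.
$$
Then $\|G_u-G_U\|_2\le C\sqrt e$. Since $-\Div(a\nabla U)=G_U-\rho\partial_t^2U$ belongs to $L_2(Q_T)$, mollification of $u$ in time gives
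$$
\fa(u(t),U(t))-\fa(u_0,u_0)=\int_0^t\big[\fa(u,\partial_tU)+(G_U-\rho\partial_t^2U,\partial_tu)\big]\,\rd s\,.
$$
Combining this with the definition of $\cR_t(u;\partial_tU)$, we get
\begin{align*}
&(\rho\partial_tu(t),\partial_tU(t))+\fa(u(t),U(t))\\
&\qquad=2E(u_0,u_1)+\cR_t(u;\partial_tU)+\int_0^t\big[(G_u,\partial_tU)+(G_U,\partial_tu)\big]\,\rd s\,.
\end{align*}
We subtract this from the sum of \eqref{EI} and the energy identity for $U$, and find
\begin{equation}\label{rel}
e(t)\le-\cR_t(u;\partial_tU)+\int_0^t(G_u-G_U,\partial_tw)\,\rd s\,.
\end{equation}
Now take $v=U+\delta\partial_tU$ in \eqref{VIt}. Since $\cR_t(U;w)=0$,
\begin{align*}
\delta\,\cR_t(u;\partial_tU)&\ge\cR_t(u;w)-\cR_t(U;w)\\
&=(\rho\partial_tw(t),w(t))+\int_0^t\big[-(\rho\partial_tw,\partial_tw)+\fa(w,w)-(G_u-G_U,w)\big]\,\rd s\,.
\end{align*}
Inserting this in \eqref{rel} and using $\|w(t)\|_2^2\le CT\int_0^te\,\rd s$, we arrive at
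$$
e(t)\le C\sqrt{e(t)}\,\|w(t)\|_2+C\int_0^te\,\rd s\le\frac12e(t)+C\int_0^te\,\rd s
$$
for a.e. $t\in(0,T)$. Gronwall's lemma gives $e=0$.
\end{proof}

\section{The Evolution Problem: Small Inertia and Large Times}\label{S6}

We return to \eqref{M} and first let $\gamma$ tend to zero.

\begin{proof}[Proof of Theorem~\ref{TG}]
Since $1/W$ is bounded, $\lambda g_W$ is Lipschitz continuous on $[-1,\infty)$, uniformly in $x$, with constant $L$ say. The parabolic problem is a Lipschitz perturbation of a convex gradient flow \cite{Br}. Its unique solution $U$, which is the one studied in \cite{LW}, belongs to $\cK$ and satisfies
\begin{equation}\label{par}
(\partial_tU+\lambda g_W(U),z-U)+(\nabla U,\nabla(z-U))\ge0\,,\qquad z\in\cA\,,
\end{equation}
for a.e. $t>0$. By \eqref{EM}, there is $C>0$ independent of $\gamma\in(0,1]$ and $u$ such that
\begin{equation}\label{unif}
\gamma^2\|\partial_tu(t)\|_2^2+\|\nabla u(t)\|_2^2+\int_0^\infty\|\partial_tu\|_2^2\,\rd s\le C\qquad\text{for a.e. }t>0\,.
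\end{equation}
Put $w:=u-U$. We take $v=U$ in \eqref{VIt} and add the time integral of \eqref{par} with $z=u$. This gives, for a.e. $t\in(0,T)$,
\begin{align*}
\frac12\|w(t)\|_2^2+\int_0^t\|\nabla w\|_2^2\,\rd s\le{}& L\int_0^t\|w\|_2^2\,\rd s-\gamma^2(\partial_tu(t),w(t))\\
&+\gamma^2\int_0^t(\partial_tu,\partial_tw)\,\rd s\,.
\end{align*}
By \eqref{unif}, the last two terms are together at most $\frac14\|w(t)\|_2^2+C\gamma^2$. Gronwall's lemma completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{TT}]
We follow the invariance argument used for $\gamma=0$ in \cite{LW}. The bound \eqref{unif} holds with a constant depending on $\gamma$, so that $(u(t))_{t\ge0}$ is bounded in $\Ho(D)$. Hence $\omega(u)$ is a non-empty subset of $\cA$. Let $t_j\to\infty$ be such that $u(t_j)\to u_*$ in $L_2(D)$, and put $v_j(t):=u(t_j+t)$ for $t\in[0,1]$. By \eqref{unif}, $\partial_tv_j\to0$ in $L_2(Q_1)$. Therefore $v_j\to u_*$ in $C([0,1];L_2(D))$ and weakly in $L_2(0,1;\Ho(D))$, and $g_W(v_j)\to g_W(u_*)$ in $L_2(Q_1)$.

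Given $z\in\cA$ and a non-zero $\theta\in C_c^\infty((0,1);[0,1])$, we test \eqref{VI} with $u+\theta(\cdot-t_j)(z-u)$. All terms containing $\partial_tv_j$ tend to zero, and the weak lower semicontinuity of the Dirichlet integral yields
$$
(\nabla u_*,\nabla(z-u_*))+\lambda(g_W(u_*),z-u_*)\ge0\,,\qquad z\in\cA\,.
$$
As $g_W(u_*)\in L_2(D)$, the regularity theory of the elliptic obstacle problem \cite[Proposition~2.8]{Ba} shows that $u_*\in H^2(D)$ and that $u_*$ is a stationary solution.

Let $\lambda>\Lambda_z$. Then every stationary solution is zipped by \cite[Corollary~3.6]{LW}. If $\zeta$ vanished on $(T,\infty)\times D$ for some $T$, the same limit would give $\Delta u_*=\lambda g_W(u_*)>0$ a.e. in $D$. This is impossible, because $\Delta u_*=0$ a.e. on the set $\{u_*=-1\}$, which has positive measure.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AP} L.~Amerio and G.~Prouse, \emph{Study of the motion of a string vibrating against an obstacle}, Rend. Mat. (6) \textbf{8} (1975), 563--585.

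\bibitem{BaS} A.~Bamberger and M.~Schatzman, \emph{New results on the vibrating string with a continuous obstacle}, SIAM J. Math. Anal. \textbf{14} (1983), 560--595.

\bibitem{Ba} V.~Barbu, \emph{Nonlinear differential equations of monotone types in Banach spaces}, Springer, New York, 2010.

\bibitem{BLNO} M.~Bonafini, V.~P.~C.~Le, M.~Novaga, and G.~Orlandi, \emph{On the obstacle problem for fractional semilinear wave equations}, Nonlinear Anal. \textbf{210} (2021), 112368.

\bibitem{BNO} M.~Bonafini, M.~Novaga, and G.~Orlandi, \emph{A variational scheme for hyperbolic obstacle problems}, Nonlinear Anal. \textbf{188} (2019), 389--404.

\bibitem{BRSS} E.~Bonetti, E.~Rocca, R.~Scala, and G.~Schimperna, \emph{On the strongly damped wave equation with constraint}, Comm. Partial Differential Equations \textbf{42} (2017), 1042--1064.

\bibitem{Br} H.~Brezis, \emph{Op\'erateurs maximaux monotones et semi-groupes de contractions dans les espaces de Hilbert}, North-Holland, Amsterdam, 1973.

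\bibitem{CM} D.~Cioranescu and F.~Murat, \emph{Un terme \'etrange venu d'ailleurs}, in Nonlinear partial differential equations and their applications, Coll\`ege de France Seminar, Vol.~II, Pitman, 1982, 98--138.

\bibitem{FF} X.~Fern\'andez-Real and A.~Figalli, \emph{On the obstacle problem for the 1D wave equation}, Math. Eng. \textbf{2} (2020), 584--597.

\bibitem{Ge} P.~G\'erard, \emph{Microlocal defect measures}, Comm. Partial Differential Equations \textbf{16} (1991), 1761--1794.

\bibitem{HP} A.~Henrot and M.~Pierre, \emph{Variation et optimisation de formes}, Springer, Berlin, 2005.

\bibitem{JMNS} J.~Jaru\v{s}ek, J.~M\'alek, J.~Ne\v{c}as, and V.~\v{S}ver\'ak, \emph{Variational inequality for a viscous drum vibrating in the presence of an obstacle}, Rend. Mat. Appl. (7) \textbf{12} (1992), 943--958.

\bibitem{KLNT} N.~I.~Kavallaris, A.~A.~Lacey, C.~V.~Nikolopoulos, and D.~E.~Tzanetis, \emph{On the quenching behaviour of a semilinear wave equation modelling MEMS technology}, Discrete Contin. Dyn. Syst. \textbf{35} (2015), 1009--1037.

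\bibitem{Ki} K.~Kikuchi, \emph{Constructing a solution in time semidiscretization method to an equation of vibrating string with an obstacle}, Nonlinear Anal. \textbf{71} (2009), e1227--e1232.

\bibitem{Kim} J.~U.~Kim, \emph{A boundary thin obstacle problem for a wave equation}, Comm. Partial Differential Equations \textbf{14} (1989), 1011--1026.

\bibitem{LW} Ph.~Lauren\c{c}ot and Ch.~Walker, \emph{A constrained model for MEMS with varying dielectric properties}, arXiv:1707.03590 (2017).

\bibitem{LWs} Ph.~Lauren\c{c}ot and Ch.~Walker, \emph{Some singular equations modeling MEMS}, Bull. Amer. Math. Soc. \textbf{54} (2017), 437--479.

\bibitem{LWd} Ph.~Lauren\c{c}ot and Ch.~Walker, \emph{Heterogeneous dielectric properties in models for microelectromechanical systems}, SIAM J. Appl. Math. \textbf{78} (2018), 504--530.

\bibitem{LS} G.~Lebeau and M.~Schatzman, \emph{A wave problem in a half-space with a unilateral constraint at the boundary}, J. Differential Equations \textbf{53} (1984), 309--361.

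\bibitem{Ma} K.~Maruo, \emph{Existence of solutions of some nonlinear wave equations}, Osaka J. Math. \textbf{22} (1985), 21--30.

\bibitem{Mu78} F.~Murat, \emph{Compacit\'e par compensation}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) \textbf{5} (1978), 489--507.

\bibitem{Mu81} F.~Murat, \emph{L'injection du c\^one positif de $H^{-1}$ dans $W^{-1,q}$ est compacte pour tout $q<2$}, J. Math. Pures Appl. (9) \textbf{60} (1981), 309--322.

\bibitem{Sc} M.~Schatzman, \emph{A hyperbolic problem of second order with unilateral constraints: the vibrating string with a concave obstacle}, J. Math. Anal. Appl. \textbf{73} (1980), 138--191.

\bibitem{So} C.~D.~Sogge, \emph{Lectures on non-linear wave equations}, second edition, International Press, Boston, 2008.

\bibitem{Ta} L.~Tartar, \emph{$H$-measures, a new approach for studying homogenisation, oscillations and concentration effects in partial differential equations}, Proc. Roy. Soc. Edinburgh Sect.~A \textbf{115} (1990), 193--230.

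\end{thebibliography}

\end{document}
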